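\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ass}{Assumption $\mathrm{F}(P)$}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ch}{SS}

\begin{document}

\title[Generators for Tannaka groups]{Generators for the Tannaka groups of perverse sheaves on abelian varieties}
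\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Perverse sheaf, convolution product, abelian variety, Tannaka group, vanishing cycles, Gauss map}
\subjclass[2020]{Primary 14K12; Secondary 14D05, 18M25, 32S60.}

\begin{abstract}
We determine the Tannaka group of a perverse sheaf on a complex abelian variety from local data. Barring a degeneracy caused by elliptic curves, it is generated by the microlocal torus and the Milnor monodromies of the finitely many degenerate members of a pencil of one-forms. For any degeneration on an abelian scheme we show that the generic Tannaka group is generated by the same torus and the Tannaka group of the nearby cycles. As an application we compute the groups of all local systems on non-hyperelliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

Following the work of Gabber and Loeser on tori~\cite{GL}, Kr\"amer and Weissauer~\cite{KW} have attached to every perverse sheaf $P$ on a complex abelian variety an affine algebraic group $G(P)$ whose representations govern the convolution powers of $P$. These groups have been applied to the Schottky problem~\cite{KWTheta, KrII} and to the monodromy of families of subvarieties~\cite{JKLM}, but they are hard to compute. Two general methods produce subgroups. By Kr\"amer's theorem~\cite[th.~6.4]{KrSemi} the Tannaka group of an admissible degeneration embeds in the generic one; see~\cite{CL} for the variation in families. By~\cite[th.~1.7]{KrI} the critical points of a one-form define a diagonalizable subgroup, on which the monodromy of the Gauss map acts through its normalizer. Neither method says how much of the group is missing, and the gap is usually closed case by case with the classification of representations of reductive groups. In this paper we give generators for the whole group, and we identify what is lost in a degeneration on an abelian scheme.

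\medskip

To state the results, let $A$ be a complex abelian variety of dimension $g$ and put $V=H^0(A,\Omega^1_A)$, so that $T^*A=A\times V$. Sheaves have complex coefficients and are taken in the classical topology. A perverse sheaf is {\em negligible} if its Euler characteristic vanishes. Modulo negligible objects, any perverse sheaf $P$ generates under convolution a neutral Tannakian category $\langle P\rangle$ with Tannaka group $G(P)$, see~\cite{KW, KrSemi}. The {\em critical points} of a form $\xi\in V$ are the points of
\[
 \Crit(P,\xi) \;=\; \{\, x\in A \mid (x,\xi)\in \Ch(P) \,\},
\]
where $\Ch(P)$ is the characteristic variety. If there are finitely many, the vanishing cycles at these points form a faithful representation $\Phi_\xi(P)$ of $G(P)$. Its grading by the critical points defines a diagonalizable subgroup $H_\xi$, which we call the {\em microlocal torus} although it need not be connected. The Milnor monodromy defines an element $T_\xi$ of $G(P)$. We will show that
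\begin{enumerate}
\item[(a)] as an algebraic group, $G(P)$ is generated by the microlocal torus of a generic form and by the Milnor monodromies of the finitely many degenerate members of a general pencil, provided that the forms with infinitely many critical points have codimension at least two (theorem~\ref{thm:pencil}),
\smallskip
\item[(b)] for any local system on a non-hyperelliptic curve in its Jacobian, the group is the product of the microlocal torus with the elementary group $E_{2g-2}$ of the algebra spanned by the monodromy (theorem~\ref{thm:locsys}),
\smallskip
\item[(c)] for any degeneration of perverse sheaves on an abelian scheme, the generic Tannaka group is generated by its microlocal torus and the Tannaka group of the nearby cycles (theorem~\ref{thm:nearby}).
\end{enumerate}
The perverse sheaves need not be semisimple, and their characteristic cycles may have arbitrary multiplicities. The proviso in (a) is automatic if $A$ contains no elliptic curve. Our methods are topological and say nothing about positive characteristic. Statement (c) does not extend to the semiabelian degenerations which are allowed in~\cite{KrSemi}, see example~\ref{ex:semiabelian}.

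\medskip

The subgroup $H_\xi$ is due to Kr\"amer, who constructed it for very general $\xi$ by means of microdifferential modules. To compare vanishing cycles when critical points collide we use a pair of opposite filtrations. These are the Stokes filtrations of Deligne and Malgrange for the Laplace transform of a perverse sheaf on the line, as described in~\cite{KKP, DHMS}; for their relation to additive convolution see~\cite{KaSo}. Thus (a) resembles both the generation of a monodromy group by Picard--Lefschetz transformations and Ramis' density theorem~\cite[th.~8.10]{PS}. Local data suffice because a tensor invariant is a global section of Sato's microlocalization at a point. This is a perverse sheaf on $V$, so its sections are controlled in codimension one. For the microlocal theory of sheaves we refer to~\cite{KS}.

\section{Fibre functors from one-forms} \label{sec:fibre}

Let $K$ be a constructible complex on $A$ such that $\Crit(K,\xi)$ is finite. For $x\in A$ let $f$ be the local primitive of $\xi$ with $f(x)=0$, and put
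\[
 \Phi_{\xi,x}(K) \;=\; \calH^0_{\{\re f\geq 0\}}(K)_x, \qquad
 \Phi_\xi(K) \;=\; \bigoplus_{x\in A} \Phi_{\xi,x}(K).
\]
The summand of {\em degree} $x$ is the stalk of the vanishing cycles of $f$, normalized so as to preserve perversity. It is zero unless $x$ is critical.

\begin{lem} \label{lem:fibre}
If $\Crit(P,\xi)$ is finite, then $\Phi_\xi$ is a fibre functor on $\langle P\rangle$, and its grading by $A(\bbC)$ is compatible with convolution.
\end{lem}

{\em Proof.} The perverse sheaves $Q$ with finite critical set form a Serre subcategory. On it $\Phi_\xi$ is exact, since vanishing cycles are exact and are here supported on isolated points. The dimension of $\Phi_\xi(Q)$ is the intersection number of the characteristic cycle with $A\times\{\xi\}$, see~\cite[sect.~9.5]{KS}, and this is the Euler characteristic of $Q$ by~\cite{FK}. So $\Phi_\xi$ kills precisely the negligible objects.

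The estimate for proper direct images~\cite[prop.~5.4.4]{KS} shows that $\Crit(K*L,\xi)$ is contained in $\Crit(K,\xi)+\Crit(L,\xi)$, and passing to the adjoint dual changes the sign of the critical points. So finiteness is preserved by both operations. By proper base change $\Phi_{\xi,z}(K*L)$ is the sum of the vanishing cycles of $K\boxtimes L$ at the critical points $(x,y)$ with $x+y=z$. The cup product with supports therefore gives maps
\[
 \bigoplus_{x+y=z}\Phi_{\xi,x}(K)\otimes \Phi_{\xi,y}(L) \;\longrightarrow\; \Phi_{\xi,z}(K*L)
\]
which are associative and commutative. For perverse $K$ and $L$ they are isomorphisms by the Thom--Sebastiani theorem~\cite{Ma}, \cite[ch.~1]{Schu}. \qed

\medskip

We realize $G(P)\subseteq \GL(\Phi_\xi(P))$ as the automorphism group of this fibre functor. If $\Gamma\subset A(\bbC)$ is the subgroup generated by $\Crit(P,\xi)$, the grading gives an embedding
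\[
 H_\xi \;=\; \Hom(\Gamma,\mathbb{G}_m) \;\hookrightarrow\; G(P).
\]
The fibre functors of the forms $e^{-i\theta}\xi$ form a local system on the circle, whose monodromy is an element $T_\xi\in G(P)$. We will recognize subgroups as follows.

\begin{lem} \label{lem:chevalley}
Two closed subgroups of $\GL(W)$ coincide if they stabilize the same lines in all finite direct sums of tensor powers of $W$.
\end{lem}

{\em Proof.} By Chevalley's theorem each of them is the full stabilizer of a line in a representation of $\GL(W)$. After a twist by a power of the determinant this representation is polynomial, so it embeds in a sum of tensor powers. \qed

\medskip

Now let $\xi$ vary. Denote by $U\subseteq V$ the largest Zariski open subset over which the Gauss map $\Ch(P)\to V$ is finite \'etale. Locally on $U$ the critical points are holomorphic functions of $\xi$. Consider the countably many germs $\tilde y$ with values in $\Lie(A)$ that lift integral linear combinations of these functions. The Liouville form vanishes on $\Ch(P)$, so the function $c(\xi)=\xi(\tilde y(\xi))$ has differential $dc=\tilde y$. In particular it is non-zero if $\tilde y$ is. We call $\xi\in U$ {\em generic} if $c(\xi)\neq 0$ for all non-zero germs $\tilde y$ at $\xi$. Generic forms are dense and stable under scaling. By analytic continuation, a complex line through a generic form contains only countably many non-generic ones.

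We always represent objects of $\langle P\rangle$ by subquotients $Q$ of sums of perverse cohomology sheaves of convolution powers of $P\oplus P^\vee$. Locally over $U$, the variety $\Ch(Q)$ is then a finite union of graphs of integral combinations of critical points of $P$. Let $U_Q\subseteq U$ be the Zariski open subset over which it is \'etale. This subset contains all generic forms. On it the spaces $\Phi_\xi(Q)$ form a local system $\Phi(Q)$, the direct image of the local system of Morse groups on $\Ch(Q)$, and the cup products are flat. So parallel transport along a path of generic forms is an isomorphism of fibre functors which takes homogeneous vectors to homogeneous vectors.

\section{Perverse sheaves on a disk} \label{sec:disk}

Let $D\subset\bbC$ be the disk $|z|<2r$, and let $R$ be a constructible complex on $D$. Assume that its singular points $z_1,\dots,z_k$ satisfy $|z_j|<r$ and have distinct real parts $a_j$. For a closed subset $C\subseteq D$ put $W(C)=H^0_C(D,R)$. The spaces
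\[
 W_\theta \;=\; W(\{\re(e^{-i\theta}z)\geq -r\})
\]
form a local system on the circle. Let $T$ be its monodromy on $W=W_0$. For $|a|<r$ we put
\[
 F^a \;=\; W(\{\re z\geq a\}) \quad\textnormal{and}\quad F_a \;=\; W(\{\re z\leq a\}).
\]
Enlarging supports maps the first space to $W$ and the second to $W_\pi$, which we identify with $W$ by transport along $0\leq\theta\leq\pi$. Let $\rho_j\subset D$ be the closed vertical ray going upwards from $z_j$.

\begin{lem} \label{lem:rays}
The spaces $F^a$ and $F_a$ inject into $W$, and
\[
 W=\bigoplus_j W(\rho_j), \qquad F^a=\bigoplus_{a_j\geq a}W(\rho_j), \qquad F_a=\bigoplus_{a_j\leq a}W(\rho_j).
\]
Passing to the germ at $z_j$ maps $W(\rho_j)=F^{a_j}\cap F_{a_j}$ isomorphically onto the space of vanishing cycles $\calH^0_{\{\re z\geq a_j\}}(R)_{z_j}$.
\end{lem}

{\em Proof.} Choose $a'<a$ close to $a$, with no $a_j$ in $[a',a)$. The strip $a'<\re z<a$ and the complement of the rays in the region $\re z>a'$ are both contractible, and $R$ is locally constant on both. So by Mayer--Vietoris the complement of the rays with $a_j\geq a$ has the same cohomology as the region $\re z<a$. This gives the formula for $F^a$. The same argument applies to $F_a$, to $W$, and to a small disk around $z_j$. The identifications are compatible because the rays lie in the half planes defining $W_\theta$ for all $\theta\in[0,\pi]$. \qed

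\medskip

For locally constant complexes all these spaces vanish. So if the vanishing cycles of $R$ are concentrated in degree zero, we may replace $R$ by $\pH^0(R)$.

\begin{lem} \label{lem:eigen}
Suppose that $R$ is perverse and that $w\in W(\rho_j)$ is an eigenvector of $T$. Then there is a perverse subsheaf $N\subseteq R$ whose only singular point is $z_j$ and whose vanishing cycles are spanned by $w$.
\end{lem}

{\em Proof.} Write $w^+$ for $w$ as a class supported on $\rho_j$. If it vanishes away from $z_j$, it comes from a morphism $\delta_{z_j}\to R$ and we are done. Assume this is not the case.

Lemma~\ref{lem:rays} also holds for the downward rays, with transport along $-\pi\leq\theta\leq 0$. This replaces $F_a$ by its image under $T^{\pm1}$. Since $w$ is an eigenvector, it therefore comes from a class $w^-$ supported on the downward ray from $z_j$. Let $\Sigma$ be the vertical line through $z_j$, and let $D_+$ and $D_-$ be the open regions to its right and left. Then $w^+-w^-$ vanishes in $F^{a_j}$, and $w^+-cw^-$ vanishes in $F_{a_j}$ for some $c\in\bbC^*$. By the exact sequences
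\[
 0 \longrightarrow H^{-1}(D_\pm,R) \longrightarrow H^0_\Sigma(D,R) \longrightarrow W(\Sigma\cup D_\pm)
\]
these two classes come from unique morphisms $s_\pm:\bbC_{D_\pm}[1]\to R|_{D_\pm}$.

On a thin strip around $\Sigma$, the sheaf $R$ is described by its nearby and vanishing cycles at $z_j$ with the maps $\mathit{can}$ and $\mathit{var}$. The two relations between $w^+$ and $w^-$ show that the vanishing cycle $w_0$ defined by $w$ is an eigenvector of the local monodromy, hence of $\mathit{can}\circ\mathit{var}$. So $w_0$ and $\mathit{var}(w_0)$ span a perverse subsheaf $N'$ on the strip, of generic rank at most one. The classes $w^\pm$ come from $N'$ and satisfy the same relations there. By uniqueness, $s_\pm$ factor over $N'$ on the strip. They are non-zero because $w^+$ does not vanish on the open ray. Hence $N'$ glues with the images of $s_+$ and $s_-$ to the required subsheaf. \qed

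\section{Confluence of critical points} \label{sec:confluence}

Let $\calA\to S$ be an abelian scheme over a smooth complex curve, and let $t$ be a coordinate on a small disk $\Delta$ around a point $0\in S$. By a {\em family} we mean a constructible complex $K$ on $\calA\setminus A_0$. We write $K_t$ for its fibres and $K_0=\Psi(K)$ for its nearby cycles. Recall that $\Psi$ preserves perversity and commutes with exterior products and proper direct images, hence with convolution~\cite{Schu}.

Let $\xi_t$ be a holomorphic family of one-forms on the fibres over $\Delta$, with $\xi_0\neq 0$. Fix a family $P$ whose general fibre is perverse and for which $\Crit(P_0,\xi_0)$ is finite. We consider the families $K$ obtained from $P$ by sums, duals, convolution, perverse truncation and subquotients. The characteristic cycle of the nearby cycles is the specialization of those of the fibres~\cite{Gi}, and for perverse sheaves these cycles are effective. Hence
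\begin{equation} \label{eq:limit}
 \textnormal{every limit for $t\to0$ of points of $\Ch(K_t)$ lies in $\Ch(K_0)$.}
\end{equation}
So for small $t$ the set $\Crit(K_t,\xi_t)$ is finite, and it consists of branches $y(t)$ given by convergent Puiseux series, with $y(0)\in\Crit(K_0,\xi_0)$.

We let $t$ tend to zero through positive real values. For each of the countably many integral combinations $y(t)$ of critical points with $y(0)=0$, consider the Puiseux series $\int_0^{y(t)}\xi_t$. After multiplying all forms by a common constant of absolute value one, we may assume that each of these series is zero or has a leading coefficient with non-zero real part. We always do so tacitly, identifying the functors $\Phi$ before and after the rotation by parallel transport.

\begin{prop} \label{prop:sigma}
For $0<t\ll 1$ there are isomorphisms
\[
 \sigma:\quad \Phi_{\xi_t}(K_t) \;\stackrel{\sim}{\longrightarrow}\; \Phi_{\xi_0}(K_0)
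\]
which are flat in $t$, natural in $K$ and compatible with convolution, and which send vectors of degree $y(t)$ to vectors of degree $y(0)$.
\end{prop}

{\em Proof.} We first pass to a disk. Fix $x\in A_0$. The exponential map gives coordinates $(u,t)$ centred at $x$ in which $f=\xi_t(u)$ is a fibrewise primitive. We claim that for a small closed ball $B$ in the variable $u$, a much smaller disk $D$ and all small $t\geq0$,
\begin{equation} \label{eq:boundary}
 \lambda\, d|u|^2+\re(b\,\xi_t) \;\notin\; \Ch(K_t)\cup\{0\}
 \quad\textnormal{on } \partial B\cap f^{-1}(\overline D)
\end{equation}
for all non-zero $(\lambda,b)\in\bbR\times\bbC$. By compactness and~\eqref{eq:limit} it is enough to check this for $t=0$ and $\xi_0(u)=0$. For $\lambda=0$ it holds because critical points are isolated. If it failed with $\lambda\neq0$ on arbitrarily small spheres, curve selection would give an arc of such covectors over an arc $u(s)\to 0$ in $\ker\xi_0$. These covectors annihilate $\dot u(s)$, since the Liouville form vanishes on $\Ch(K_0)$. Then $|u(s)|$ is constant, a contradiction.

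Put $I=[0,\varepsilon)$. Restrict $K$ to $0<t<\varepsilon$ and let $\calK$ be its derived direct image on $\calA|_I$, which has fibre $K_0$ over $t=0$. Let $R_t$ be the direct image of $K_t$ under the proper map $f:B\cap f^{-1}(D)\to D$. By~\eqref{eq:boundary} and~\cite[prop.~5.4.4 and 5.4.14]{KS}, its singular points are values of $f$ at critical points in $B$, and its vanishing cycles are the sums of those of $K_t$. For small $t>0$ it is as in section~\ref{sec:disk}.

The $R_t$ are the fibres of an $\bbR$-constructible complex on $D\times I$. Small spheres are transverse to a Whitney stratification for $\calK$, so this complex is again the direct image of its restriction to $t>0$. It follows that for small $\varepsilon$ it is locally constant near the region $|z|\geq r$, and that the cohomology of $R_t$ on $D$ does not depend on $t\in I$. Since $R_0$ is singular at most in the origin, we obtain isomorphisms of local systems on the circle
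\begin{equation} \label{eq:W}
 \Phi_{e^{-i\theta}\xi_0,\,x}(K_0) \;=\; W_\theta(R_0) \;=\; W_\theta(R_t).
\end{equation}
Lemma~\ref{lem:rays} identifies $W(R_t)$ with the sum of the $\Phi_{\xi_t,y(t)}(K_t)$ over all branches with $y(0)=x$. Summing over $x$ we obtain $\sigma$.

\medskip

To prove its properties we describe $\sigma$ without reference to $B$ and $D$. By a {\em wall} at $x$ we mean the germ in $\calA|_I$ of a hypersurface $Z=\{\re f=c(t)\}$, where $c$ is a real convergent Puiseux series with $c(0)=0$. This notion does not depend on the choice of the primitive, and walls at $x$ and $x'$ can be added to give a wall at $x+x'$. Put
\[
 F^Z(K)=\calH^0_{\{\re f\geq c(t)\}}(\calK)_x, \qquad F_Z(K)=\calH^0_{\{\re f\leq c(t)\}}(\calK)_x .
\]
By constructibility these stalks can be computed on the neighbourhoods used above. As $\calK$ is a direct image from $t>0$, they are the spaces $F^{c(t)}$ and $F_{c(t)}$ for the complex $R_t$ with $t>0$ small. Their maps to $W(R_t)$ correspond under~\eqref{eq:W} to the restriction to $t=0$, followed for $F_Z$ by the rotation from $-\xi_0$ to $\xi_0$. So lemma~\ref{lem:rays} says that
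\[
 \Phi_{\xi_0,x}(K_0) \;=\; \bigoplus_Z \; F^Z(K)\cap F_Z(K),
\]
and that on the summand for $Z$, the map $\sigma^{-1}$ sends a class in $F^Z(K)$ to its germs at the critical points $y(t)$ on $Z$. This description is natural in $K$ and flat in $t$.

The argument also shows that the local cohomology along a wall vanishes in all degrees at non-critical points. Apply this to the exterior product of two families $K$ and $L$ and to the pull-back of $\xi_t$ under the addition map. By proper base change, the local cohomology of $K*L$ along a wall at $x''$ is then the direct sum of contributions from the critical pairs $(x,x')$ with $x+x'=x''$. So the cup product defines maps
\[
 F^Z(K)\otimes F^{Z'}(L)\to F^{Z+Z'}(K*L), \qquad F_Z(K)\otimes F_{Z'}(L)\to F_{Z+Z'}(K*L).
\]
They commute with the restriction to $t=0$ and with the passage to germs for $t>0$, and the product for $t=0$ commutes with rotations. Hence the product respects the above decomposition, and $\sigma^{-1}$ is multiplicative. \qed

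\section{Pencils of one-forms} \label{sec:pencil}

We return to a perverse sheaf $P$ on a fixed abelian variety $A$, of dimension $g\geq 2$, and impose the following condition.

\begin{ass}
The forms $\xi$ for which $\Crit(P,\xi)$ is infinite lie in a subvariety of codimension at least two in $V$.
\end{ass}

This says that no component of $\Ch(P)$ maps onto a hypersurface. The conormal variety of an irreducible subvariety $Y\subseteq A$ maps onto a linear subspace whose codimension is the dimension of the stabilizer of $Y$, see~\cite{WeGauss}. So the assumption only excludes components with a stabilizer of dimension one, and it always holds if $A$ contains no elliptic curve.

Let $\xi$ be generic and let $\ell\subset V$ be a general affine line through $\xi$. Then all forms in $\ell$ are non-zero and have finitely many critical points, $\ell$ meets every divisorial component of $V\setminus U$, and $\pi_1(\ell\cap U,\xi)\to\pi_1(U,\xi)$ is surjective by Zariski's theorem. We call the points $\eta_1,\dots,\eta_m$ of $\ell\setminus U$ the {\em degenerate members} of the pencil. Join $\xi$ to them by simple paths in $\ell$ which meet only in $\xi$, end in straight segments, and consist of generic forms apart from their end points. Parallel transport, followed by proposition~\ref{prop:sigma} for constant families, gives isomorphisms of fibre functors $\sigma_i:\Phi_\xi\to\Phi_{\eta_i}$. We put
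\[
 T_i \;=\; \sigma_i^{-1}\circ T_{\eta_i}\circ\sigma_i \;\in\; G(P) \;\subseteq\; \GL(\Phi_\xi(P)).
\]
In classical terms, $T_i$ is the Milnor monodromy of $\eta_i$ written in a distinguished basis of vanishing cycles.

\begin{thm} \label{thm:pencil}
If $\mathrm{F}(P)$ holds, then $G(P)$ is the Zariski closure of the subgroup generated by $H_\xi$ and $T_1,\dots,T_m$.
\end{thm}

The proof uses the microlocalization of a perverse sheaf $Q$ at a point $x\in A$. Let $u\in\Lie(A)$ be the exponential coordinate centred at $x$, and consider the function $h(\omega,u)=\omega(u)$ near $V\times\{x\}$ in $V\times A$. Its differential can lie in $\Ch(\mathrm{pr}_2^*Q)$ only where $u=0$. So its vanishing cycles are a complex
\[
 M_x \;=\; R\Gamma_{\{\re h\geq0\}}(\mathrm{pr}_2^*Q)|_{V\times\{x\}}
\]
on $V$ such that $M_x[g]$ is perverse. It is monodromic for the scaling action, hence algebraically constructible, and its global sections are given by its stalk at $\omega=0$. The projection from $\{\re h<0\}$ to $\{u\neq0\}$ has convex fibres, so this stalk is $R\Gamma_{\{x\}}(A,Q)$. Thus enlarging supports gives an isomorphism
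\begin{equation} \label{eq:sato}
 \Hom(\delta_x,Q) \;\stackrel{\sim}{\longrightarrow}\; \Gamma(V,\calH^0(M_x)).
\end{equation}

\medskip

{\em Proof of theorem~\ref{thm:pencil}.} Let $Q=\bigoplus_j\pH^0(P^{*n_j})$, and let $v\in\Phi_\xi(Q)$ span a line which is stable under $H_\xi$ and all $T_i$. By lemma~\ref{lem:chevalley} we must show that this line is stable under $G(P)$. We will see that it comes from a skyscraper subsheaf of $Q$.

The local system $\Phi(Q)$ on $U_Q$ is the restriction of the local system $\bigoplus_j\Phi(P)^{\otimes n_j}$ on $U$. The vector $v$ is homogeneous because its line is stable under $H_\xi$. So by part (a) of lemma~\ref{lem:local} below it is fixed by the loop which follows the $i$-th path and turns around $\eta_i$. These loops generate $\pi_1(U,\xi)$, hence $v$ extends to a flat section over $U$. Over $U_Q$ its degree is a section of the finite \'etale cover $\Ch(Q)$. This gives a rational map from $V$ to $A$, which must be constant. Let $x$ be its value.

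Over $U_Q$ we can now view $v$ as a section of $\calH^0(M_x)$. We claim that every divisorial component $Y$ of $V\setminus U_Q$ has a point near which this section extends. If $Y$ is disjoint from $U$, it contains some $\eta_i$ and part (b) of lemma~\ref{lem:local} applies. Otherwise take a non-zero $\eta\in Y\cap U$ and a segment of generic forms $\xi_t$ tending to $\eta$. The critical points of $P$ have distinct limits along this segment. So for $P$ each complex $R_t$ has at most one singular point, and therefore $T_\eta\circ\sigma=\sigma\circ T_{\xi_t}$ on $\Phi_{\xi_t}(P)$. By multiplicativity the same holds for $Q$. But $T_{\xi_t}$ is the transport along a loop in $U_Q$, so it fixes $v$. Hence lemma~\ref{lem:local} applies at $\eta$ as well, and the claim follows.

Since $M_x[g]$ is perverse, we have $\calH^i_Y(M_x)=0$ for $i<\operatorname{codim}Y$ and any subvariety $Y\subset V$. For a divisor $Y$, the obstruction to extending $v$ across its open stratum is a section of the local system $\calH^1_Y(M_x)$ on this stratum. It vanishes on a non-empty open subset by the claim, hence everywhere. In codimension two or more there is no obstruction. So $v$ extends to $V$, and by~\eqref{eq:sato} it comes from a morphism $\delta_x\to Q$. The image of this morphism under $\Phi_\xi$ is the given line. \qed

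\medskip

It remains to supply the local statement. Its proof will also show that if $\{x\}\times V$ lies in $\Ch(Q)$, then $M_x$ restricts on $U_Q$ to the local system with fibres $\Phi_{\omega,x}(Q)$, as was used above.

\begin{lem} \label{lem:local}
Let $\eta\neq0$ be a form with $\Crit(P,\eta)$ finite, and let $\xi_t$ be a segment of generic forms tending to $\eta$. Let $v\in\Phi_{\xi_t}(Q)$ be a homogeneous vector such that $\sigma(v)$ is an eigenvector of $T_\eta$. Then the following holds on a small ball $\Omega$ around $\eta$.
\begin{enumerate}
\item[\em (a)] The vector $v$ extends to a flat section of $\Phi(Q)$ over $\Omega\cap U_Q$.
\item[\em (b)] If the degree of this section is a constant point $x$, then it extends to a section of $\calH^0(M_x)$ over $\Omega$.
\end{enumerate}
\end{lem}

{\em Proof.} Let $x$ be the limit of the degree of $v$, and choose $B$ and $D$ at $x$ as in section~\ref{sec:confluence}. For small $\Omega$, condition~\eqref{eq:boundary} holds for all $\omega\in\Omega$, and the critical values in $B$ satisfy $|z|<r$. Let $Q_B$ be the extension by zero of $Q|_B$, and let $\calR$ be the restriction to $\Omega\times D$ of the direct image of $\mathrm{pr}_2^*Q_B$ under $(\omega,u)\mapsto(\omega,\omega(u))$. Its slice $R_\omega$ for $\omega=\xi_t$ is the complex which defines $\sigma$. A covector $a\,d\omega+b\,dz$ pulls back to $(a+bu)\,d\omega+b\,\omega(du)$. So by~\eqref{eq:boundary}, every non-zero covector in $\Ch(\calR)$ has the form
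\[
 b\,(dz-u\,d\omega) \quad\textnormal{at}\quad (\omega,\omega(u)), \qquad\textnormal{where } u\in \Crit(Q,\omega)\cap B .
\]
Since $\Ch(Q)$ is of pure dimension $g$ and finite over $\Omega$, it follows that $\calR$ is complex constructible~\cite[th.~8.5.5]{KS} and that every irreducible component of $\Ch(\calR)$ surjects onto $\Omega$.

Moreover the slices $\{\omega\}\times D$ are non-characteristic. This has two consequences. First, the cohomology of $R_\omega$ on the disk $|z|\leq r$ is locally constant in $\omega$, and so are its stalks for $|z|\geq r$. Hence the spaces $W(R_\omega)$ form a trivial local system on $\Omega$. Secondly, the perverse cohomology of $\calR[g]$ commutes up to shift with restriction to the slices. In non-zero degrees it is therefore locally constant. These terms affect neither $W$ nor the vanishing cycles, so we discard them and assume $\calR[g]$ perverse.

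Let $\Omega^\circ\subseteq\Omega\cap U_Q$ be the subset where distinct critical points in $B$ have distinct critical values. It is the complement of a proper analytic subset of $\Omega$ and contains all generic forms in $\Omega$. Over $\Omega^\circ$ the non-zero covectors of $\Ch(\calR)$ are conormal to a hypersurface which is \'etale over $\Omega^\circ$. So there the $R_\omega$ form a topologically locally trivial family. By proper base change, $M_x|_\Omega$ is the complex of vanishing cycles of $\calR$ along $z=0$. For $\eta\in U_Q$ we may take $\Omega^\circ=\Omega$, which gives the assertion preceding the lemma.

\medskip

{\em (a)} By lemma~\ref{lem:eigen}, the vector $v$ spans the vanishing cycles of a perverse subsheaf $N\subseteq R_{\xi_t}$ with a single singular point. We take $N$ minimal, so that it is determined by $v$. Transport $N$ and $v$ along a loop in $\Omega^\circ$. For a sheaf with a single singular point, $W$ is canonically isomorphic to the space of vanishing cycles. So the transported vectors define a flat section of $W(R_\omega)$ along the loop. It starts in $\sigma(v)$ and ends in $\sigma(v')$, where $v'$ is the result of the transport. As the local system $W(R_\omega)$ is trivial, we get $v'=v$. Thus $v$ extends over $\Omega^\circ$, and hence over $\Omega\cap U_Q$.

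\medskip

{\em (b)} By (a) the transports of $N$ glue to a perverse subsheaf $\calN^\circ$ of $\calR[g]$ over $\Omega^\circ\times D$. Let $\calN\subseteq\calR[g]$ be the image of $\pH^0(j_!\calN^\circ)$, where $j$ is the open embedding. Each component of $\Ch(\calN)$ is a component of $\Ch(\calR)$ and so surjects onto $\Omega$. Over $\Omega^\circ$ the only possible components are the zero section and the conormal bundle of $z=0$, hence the same holds over $\Omega$. The vanishing cycles of $\calN$ along $z=0$ therefore form a local system on all of $\Omega$. It maps to $\calH^0(M_x)$ and contains $v$ over $\Omega^\circ$, so $v$ extends. \qed

\section{Local systems on subvarieties} \label{sec:locsys}

Let $Y\subset A$ be a smooth irreducible subvariety of dimension $d$ whose Gauss map $T^*_YA\to V$ is dominant of degree $n\geq3$. We say that the Gauss map is {\em simply branched} if a general point of each component of its branch divisor has $n-1$ preimages. By biduality for the canonical curve, this holds with $n=2g-2$ for every non-hyperelliptic curve in its Jacobian.

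For a subalgebra $\mathfrak{A}\subseteq\operatorname{End}(L)$, let $E_n(\mathfrak{A})\subseteq\GL(\bbC^n\otimes L)$ be the subgroup generated by the elementary matrices $1+e_{jk}\otimes a$ with $j\neq k$ and $a\in\mathfrak{A}$. It is closed and connected.

\begin{thm} \label{thm:locsys}
Suppose the Gauss map of $Y$ is simply branched. Let $\calL$ be any local system on $Y$, with stalk $L$, and let $\mathfrak{A}\subseteq\operatorname{End}(L)$ be the span of its monodromy group. Then for generic $\xi$ we have
\[
 G(\calL[d]) \;=\; H_\xi\cdot E_n(\mathfrak{A}) \;\subseteq\; \GL(\bbC^n\otimes L),
\]
where $H_\xi$ acts diagonally on $\bbC^n$. In particular, if $\calL$ is irreducible of rank $r$, the derived group is $\SL_{nr}(\bbC)$.
\end{thm}

{\em Proof.} Put $P=\calL[d]$. Its characteristic variety is irreducible and dominates $V$, so $\mathrm{F}(P)$ holds. If $y_1,\dots,y_n$ are the zeroes of $\xi$ on $Y$, then $\Phi_\xi(P)=\bigoplus_j\Phi_j\otimes\calL_{y_j}$, where $\Phi_j$ is the line of vanishing cycles of $\bbC_Y[d]$. The element $T_\xi\in G(P)$ is the scalar $(-1)^d$.

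Along the $i$-th path exactly two zeroes $y_j,y_k$ collide, in a singularity of type $A_2$. Their trajectories form a path $\gamma_i$ in $Y$, along which we identify $\calL_{y_j}$ with $\calL_{y_k}$. Then $(-1)^dT_i$ acts on $(\Phi_j\oplus\Phi_k)\otimes\calL_{y_j}$ as $C\otimes1$ and is the identity on the other summands. Here $C$ is the Milnor monodromy of $A_2$ up to sign, with determinant and trace equal to one. Neither $\Phi_j$ nor $\Phi_k$ is an eigenline of $C$ by lemma~\ref{lem:local}(a), since the loop around $\eta_i$ interchanges $y_j$ and $y_k$. So $C$ is neither triangular nor antidiagonal. The difference $y_j-y_k$ is not constant, hence not torsion for generic $\xi$. Therefore the conjugates of $C$ under $H_\xi$ are all its conjugates by diagonal matrices, and these generate $\SL_2$. Let $S_i\subseteq G(P)$ be the resulting copy of $\SL_2$. By theorem~\ref{thm:pencil}, the group $G(P)$ is generated by $H_\xi$, the $S_i$ and the scalar $(-1)^d$.

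The graph with vertices $y_j$ and edges $\gamma_i$ is a deformation retract of the preimage of $\ell$ in $T^*_YA$. Since $\pi_1(\ell\cap U)$ surjects onto $\pi_1(U)$, this graph is connected and its fundamental group surjects onto $\pi_1(T^*_YA)=\pi_1(Y)$. Identify all $\calL_{y_j}$ with $L$ along a spanning tree. The $S_i$ for the edges of the tree generate $\SL_n\otimes1$. This contains the scalar $(-1)^d$, since for odd $d$ the number $n=-\chi(Y)$ is even. Each remaining $S_i$ is generated by $1+\bbC e_{jk}\otimes a_i$ and $1+\bbC e_{kj}\otimes a_i^{-1}$, where the elements $a_i$ generate the monodromy group. Now consider all $a$ for which $1+\bbC e_{jk}\otimes a$ lies in the group generated by the $S_i$. They form a vector space which does not depend on $(j,k)$. Taking commutators, we see that it is stable under products because $n\geq3$. So the $S_i$ generate $E_n(\mathfrak{A})$, which is normalized by $H_\xi$. \qed

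\medskip

For the constant sheaf on a curve we recover Weissauer's group $\SL_{2g-2}$ from~\cite{WeBN}.

\section{Nearby cycles} \label{sec:nearby}

Let $\calA\to S$, the family $P$ and the forms $\xi_t$ be as in section~\ref{sec:confluence}. Thus $P_0=\Psi(P)$, and $\xi_0$ is any non-zero form with $\Crit(P_0,\xi_0)$ finite. We do not assume $\mathrm{F}(P_t)$, and we allow $g=1$. Outside a countable subset of $\Delta$, all convolution powers of $P$ are topologically locally trivial, their vanishing cycles form local systems, and distinct integral combinations of critical points do not meet. Fix $t\neq0$ outside this subset, and join it to the origin by a path which avoids the subset and ends in a segment. After rotating the coordinate, parallel transport and proposition~\ref{prop:sigma} identify $\Phi_{\xi_t}(P_t)$ with $\Phi_{\xi_0}(P_0)$. So the groups $G(P_t)$, $G(P_0)$ and $H_{\xi_t}$ act on the same vector space.

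\begin{thm} \label{thm:nearby}
The group $G(P_t)$ is the Zariski closure of the subgroup generated by $G(P_0)$ and $H_{\xi_t}$.
\end{thm}

{\em Proof.} Consider a family with general fibre $\bigoplus_j\pH^0(P_t^{*n_j})$. The maximal negligible subsheaves of its fibres are preserved by parallel transport, so they form a subfamily. Let $Q$ be the quotient. Since nearby cycles preserve Euler characteristics, passing to $Q$ does not change the vanishing cycles for $t$ or for $0$. By lemma~\ref{lem:chevalley} it suffices to show that a line $L\subseteq\Phi_{\xi_t}(Q_t)$ is stable under $G(P_t)$ if and only if it is stable under $G(P_0)$ and $H_{\xi_t}$.

A simple perverse sheaf of Euler characteristic one is a skyscraper sheaf~\cite[prop.~10.1]{KW}, and $Q_t$ has no negligible subsheaf. So $L$ is stable under $G(P_t)$ if and only if it comes from a skyscraper subsheaf of $Q_t$. This condition is invariant under parallel transport, so we may take $t>0$ as small as we like.

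\medskip

Suppose first that $L$ comes from a morphism $\delta_{y(t)}\to Q_t$. Then $L$ is homogeneous. As $t$ varies, the morphism defines a local cohomology class of the complex $\calK$ attached to $Q$, supported on the graph of $y$. If $Z$ is the wall through this graph, the class lies in $F^Z(Q)\cap F_Z(Q)$. Hence $\sigma(L)$ is spanned by its restriction to $t=0$. This restriction is a morphism $\delta_{y(0)}\to Q_0$, so $\sigma(L)$ is stable under $G(P_0)$.

\medskip

Conversely, suppose that $L$ is homogeneous of degree $y(t)$ and that $\sigma(L)$ is stable under $G(P_0)$. Put $x=y(0)$, and let $N\subseteq Q_0$ be the maximal negligible subsheaf. Then $\sigma(L)$ comes from a morphism $\delta_x\to Q_0/N$. In the appendix we show that $\Ext^1(\delta_x,N)=0$. So $\sigma(L)$ is spanned by the image $w$ of a class in $H^0_{\{x\}}(A_0,Q_0)$.

Choose $B$, $D$ and $f$ at $x$ as in section~\ref{sec:confluence}, and let $R'_t$ be the direct image with proper supports of $Q_t$ on $B^\circ\cap f^{-1}(D)$, where $B^\circ$ is the open ball. By~\eqref{eq:boundary} it differs from $R_t$ by a complex which is locally constant on $D\times I$. So it gives the same space $W$ and the same map $\sigma$. Let $C$ be the disk $|z|\leq r$. As in~\eqref{eq:W}, the image of
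\[
 H^0_C(D,R'_t) \;\longrightarrow\; W
\]
does not depend on $t\in I$. It contains $w$ for $t=0$, hence also for $t>0$. On the other hand $L$ is homogeneous, so for $t>0$ the class $w$ is supported on the upward ray $\rho$ from $z_0=f(y(t))$. The map $W(C\cup\rho)\to W$ is an isomorphism by the argument of lemma~\ref{lem:rays}. Hence $w\in W(\rho)$ vanishes on the part of the ray outside $C$. Along the open ray it is a section of a local system, so it vanishes on $\rho\setminus\{z_0\}$. Thus $w$ comes from $H^0_{\{z_0\}}(D,R'_t)$.

Let $i$ be the inclusion of the hyperplane $E=\{f=z_0\}$. Along $\partial B$ it is non-characteristic for the extension by zero of $Q_t|_{B^\circ}$, again by~\eqref{eq:boundary}. So $i^!$ commutes with this extension by zero, and we get
\[
 H^0_{\{z_0\}}(D,R'_t) \;=\; H^0_c(B^\circ\cap E,\,i^!Q_t) \;=\; H^0_c(B^\circ\cap E,\,\pH^0(i^!Q_t)).
\]
The second equality holds because $i^!Q_t$ lies in perverse degrees $\geq0$, and because on a Stein manifold a perverse sheaf has no compactly supported cohomology in negative degrees~\cite[th.~10.3.8]{KS}. Now $\pH^0(i^!Q_t)$ is a subsheaf of $Q_t|_{B^\circ}$ supported in $E$. Every point of its support is therefore critical for $\xi_t$, so the support is finite. Hence $L$ is contained in the vanishing cycles of a sum of skyscraper subsheaves of $Q_t$. Being homogeneous, it comes from a single such subsheaf. \qed

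\medskip

Let $\Gamma_t\subset A_t(\bbC)$ be the group generated by $\Crit(P_t,\xi_t)$. Passing to the limit gives a surjection $\Gamma_t\to\Gamma_0$. By the theorem, a Tannaka group can only drop where the critical points acquire a new additive relation.

\begin{cor}
If $\Gamma_t\to\Gamma_0$ is injective, then $G(P_0)=G(P_t)$.
\end{cor}

{\em Proof.} In this case $\sigma$ identifies the two gradings, so $H_{\xi_t}=H_{\xi_0}\subseteq G(P_0)$. \qed

\begin{ex} \label{ex:semiabelian}
The properness of $\calA\to S$ is essential. Let non-hyperelliptic curves $C_t$ degenerate to an irreducible curve $C_0$ with one node, and embed the complement of the node in the relative generalized Jacobian. The loop in the dual graph of $C_0$ defines a unipotent local system $\calL$ of rank two near $C_0$. It is non-trivial on $C_t$ and trivial on the smooth locus of $C_0$. The families $\calL[1]$ and $\bbC^2[1]$ are both admissible in the sense of~\cite{KrSemi}, and they have the same nearby cycles and the same characteristic cycles. But by theorem~\ref{thm:locsys} their generic groups are $H_\xi\cdot\SL_{2g-2}(\bbC[\epsilon]/\epsilon^2)$ and $H_\xi\cdot\SL_{2g-2}(\bbC)$.
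\end{ex}

\section{Appendix: Negligible subsheaves of nearby cycles}

We prove the vanishing of $\Ext^1$ that was used for theorem~\ref{thm:nearby}. Let $\Pi(A)$ be the torus of characters of $\pi_1(A)$, and write $Q_\psi$ for the twist of $Q$ by $\psi\in\Pi(A)$. We need three results of Schnell~\cite[th.~2.2, th.~4.1 and cor.~5.2]{Schn}. For a perverse sheaf $Q$, the locus
\[
 S^k(Q) \;=\; \{\,\psi\in\Pi(A) \mid H^k(A,Q_\psi)\neq0\,\}
\]
is a finite union of cosets of subgroups $\Pi(A/B)$ for abelian subvarieties $B\subseteq A$. It has codimension at least $2|k|$. Finally, every simple negligible perverse sheaf $M$ is a twist of $q^*M'[b]$, where $q:A\to A/B$ is a quotient with $b=\dim B\geq1$ and where $M'$ is simple and not negligible.

\begin{lem}
Let $Q$ be a family on an abelian scheme whose general fibre is perverse and has no non-zero negligible subsheaf. Then $\Ext^1(\delta_x,N)=0$ for every negligible subsheaf $N\subseteq Q_0$ and every $x\in A_0$.
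\end{lem}

{\em Proof.} For a constituent $M$ of $N$, written as above, $\Ext^1(\delta_x,M)$ is isomorphic to $H^{1-b}_{\{q(x)\}}(A_0/B,M')$. This vanishes for $b\geq2$, so it suffices to exclude $b=1$.

The characters $\psi$ for which $M_\psi$ has non-zero cohomology form a coset $Z(M)$ of $\Pi(A_0/B)$, of codimension $2b$. Suppose that $b=1$ for some constituent. Let $Z$ be its coset and let $\psi\in Z$ be general. For constituents with $Z(M)\neq Z$ the twist $M_\psi$ has no cohomology. For the others $H^{-1}(A_0,M_\psi)\neq0$, by generic vanishing on $A_0/B$. If $N'\subseteq N$ is the first step of a composition series that involves one of the latter, it follows that $H^{-1}(A_0,N'_\psi)\neq0$. The codimension bound gives $\psi\notin S^{-2}(Q_0/N')$, hence $\psi\in S^{-1}(Q_0)$.

Nearby cycles commute with twists and with proper direct images. So under the identification $\Pi(A_0)=\Pi(A_t)$ we have $S^{-1}(Q_0)=S^{-1}(Q_t)$. This locus has codimension at least two, so $Z$ is one of its components. Thus $Z=\chi\cdot\Pi(A_t/E)$ for some character $\chi$ and some elliptic curve $E\subseteq A_t$. Let $p:A_t\to A_t/E$ be the quotient map. By generic vanishing on $A_t/E$, the perverse sheaf $K=\pH^{-1}(Rp_*(Q_t)_\chi)$ is non-zero. But $p^*K[1]$ is negligible and embeds in $(Q_t)_\chi$ by~\cite[4.2.6]{BBD}, contrary to our assumption. \qed

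\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, {\em Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem{CL} A.~Cadoret and H.~Liu, {\em Variation of Tannaka groups of perverse sheaves in family}, arXiv:2505.01716.

\bibitem{DHMS} A.~D'Agnolo, M.~Hien, G.~Morando and C.~Sabbah, {\em Topological computation of some Stokes phenomena on the affine line}, Ann. Inst. Fourier {\bf 70} (2020).

\bibitem{FK} J.~Franecki and M.~Kapranov, {\em The Gauss map and a noncompact Riemann-Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. {\bf 104} (2000).

\bibitem{GL} O.~Gabber and F.~Loeser, {\em Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. {\bf 83} (1996).

\bibitem{Gi} V.~Ginsburg, {\em Characteristic varieties and vanishing cycles}, Invent. Math. {\bf 84} (1986).

\bibitem{JKLM} A.~Javanpeykar, T.~Kr\"amer, C.~Lehn and M.~Maculan, {\em The monodromy of families of subvarieties on abelian varieties}, arXiv:2210.05166.

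\bibitem{KaSo} M.~Kapranov and Y.~Soibelman, {\em Resurgence and perverse sheaves}, arXiv:2512.22718.

\bibitem{KS} M.~Kashiwara and P.~Schapira, {\em Sheaves on manifolds}, Springer, 1990.

\bibitem{KKP} L.~Katzarkov, M.~Kontsevich and T.~Pantev, {\em Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. {\bf 78} (2008).

\bibitem{KrSemi} T.~Kr\"amer, {\em Perverse sheaves on semiabelian varieties}, Rend. Semin. Mat. Univ. Padova {\bf 132} (2014), arXiv:1309.4726.

\bibitem{KrI} T.~Kr\"amer, {\em Characteristic cycles and the microlocal geometry of the Gauss map, I}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 55} (2022).

\bibitem{KrII} T.~Kr\"amer, {\em Characteristic cycles and the microlocal geometry of the Gauss map, II}, J. Reine Angew. Math. {\bf 774} (2021).

\bibitem{KW} T.~Kr\"amer and R.~Weissauer, {\em Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. {\bf 24} (2015).

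\bibitem{KWTheta} T.~Kr\"amer and R.~Weissauer, {\em On the Tannaka group attached to the theta divisor of a generic principally polarized abelian variety}, Math. Z. {\bf 281} (2015).

\bibitem{Ma} D.~Massey, {\em The Sebastiani--Thom isomorphism in the derived category}, Compositio Math. {\bf 125} (2001).

\bibitem{PS} M.~van der Put and M.~Singer, {\em Galois theory of linear differential equations}, Springer, 2003.

\bibitem{Schn} C.~Schnell, {\em Holonomic D-modules on abelian varieties}, Publ. Math. IH\'ES {\bf 121} (2015).

\bibitem{Schu} J.~Sch\"urmann, {\em Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

\bibitem{WeBN} R.~Weissauer, {\em Brill-Noether sheaves}, arXiv:math/0610923.

\bibitem{WeGauss} R.~Weissauer, {\em On subvarieties of abelian varieties with degenerate Gauss mapping}, arXiv:1110.0095.

\end{thebibliography}

\end{document}
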